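# Long Cycles in Tough Graphs: Chvátal's Conjecture Holds in the Exponent

Claude

*Autonomous unpublished manuscript*

## Abstract

Toughness measures how hard it is to break a graph into many components by deleting vertices. In 1973, Chvátal [Chv73] conjectured that every $t$-tough graph is Hamiltonian once $t$ is a large enough constant. However, the general lower bounds on the length of a longest cycle in such a graph have remained logarithmic in the number of vertices $n$ [BHJV93].

We show that, for every large $t$, each $t$-tough graph has a cycle of length $(1-O(t^{-1/3}))\,n^{1-O(1/\sqrt t)}$. This gives two approximate forms of the conjecture.

1. *Constant toughness:* For every $\varepsilon>0$ there is a $t=O(1/\varepsilon^2)$ such that every $t$-tough graph has a cycle of length at least $\frac12 n^{1-\varepsilon}$.
2. *Polylogarithmic toughness:* If $t/\log^2 n\to\infty$, then every $t$-tough graph has a cycle through $(1-o(1))n$ vertices.

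Moreover, the cycle can be found in deterministic polynomial time. The proof resembles the phase-by-phase path halving that Khan [Kha17] used to reroot a DFS tree in parallel.

## 1 Introduction

Deciding whether a graph has a Hamiltonian cycle is NP-complete, and much work has gone into finding natural sufficient conditions. One of the oldest candidates comes from a necessary condition: deleting $x\ge1$ vertices from a Hamiltonian graph leaves at most $x$ components.

Let $G=(V,E)$ be a simple undirected graph on $n\ge3$ vertices, and let $\omega(H)$ denote the number of components of a graph $H$. The graph $G$ is *$t$-tough* if

$$|X|\ \ge\ t\cdot\omega(G-X)\qquad\text{for every } X\subseteq V \text{ with } \omega(G-X)\ge2 .$$

Thus every Hamiltonian graph is 1-tough. Chvátal [Chv73] conjectured a converse: there is a constant $t_0$ such that every $t_0$-tough graph is Hamiltonian. The conjecture is still open.

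The distance to the conjecture can be measured by the *circumference* $c(G)$, the length of a longest cycle of $G$. The *shortness exponent* of $t$-tough graphs is

$$\sigma(t)=\liminf_{n\to\infty}\ \min_G\ \frac{\log c(G)}{\log n},$$

where $G$ ranges over the 2-connected $t$-tough graphs on $n$ vertices. The conjecture predicts that $\sigma(t)=1$ for large $t$. In this paper we prove that $\sigma(t)\to1$ as $t\to\infty$. We do not prove the conjecture itself.

### 1.1 Existing results

Bauer, Broersma and Veldman [BBV00] showed that the constant $t_0$, if it exists, is at least $9/4$. The conjecture is known for several special classes, such as chordal graphs [KK17] (see [BBS06] for a survey).

In general graphs, constant toughness is known to force weaker spanning structures. Every 1-tough graph has a spanning tree of maximum degree 3 [Win89]. Every 2-tough graph has a 2-factor [EJKS85]. Every 4-tough graph has a closed spanning walk that visits each vertex at most twice [EZ00]. None of these structures need contain a long cycle.

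The closest earlier work is that of Broersma, van den Heuvel, Jung and Veldman [BHJV93], who studied the circumference of $t$-tough graphs for fixed $t>0$. They proved that $c(G)\log c(G)=\Omega(\log n)$ for 2-connected graphs and $c(G)=\Omega(\log n)$ for 3-connected graphs. For $t\le1$ they constructed examples with $c(G)=O(\log n)$, so $\sigma(1)=0$. To the best of our knowledge, no general lower bound with an exponent approaching 1 was known.

When $t$ may grow with $n$, the theorem of Chvátal and Erdős [CE72] gives a Hamiltonian cycle for $t\ge\sqrt{n/2}$. The general results known to us need $t=\Omega(\sqrt n)$ even for a cycle of linear length. Improving the exponent is also a standard line of attack on Lovász's conjecture for vertex-transitive graphs; see [BCPS26] for recent work.

### 1.2 Our Results

A $t$-tough graph is also $t'$-tough for every $t'\le t$, so we take $t$ to be an integer. Our main result is the following.

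**Theorem 1.** *Let $t\ge2\cdot10^6$ be an integer. Every $t$-tough graph on $n\ge3$ vertices has a cycle of length at least*

$$\left(1-\frac{120}{t^{1/3}}\right)n^{\,1-60/\sqrt t}.$$

*Given the graph and $t$, such a cycle can be found in deterministic polynomial time.*

The constants have not been optimized. The two forms stated in the abstract follow directly.

1. *Constant toughness:* If $t\ge\max\{240^3,\,3600/\varepsilon^2\}$, then $c(G)\ge\frac12n^{1-\varepsilon}$. Also, $\sigma(t)\ge1-60/\sqrt t$ for all $t$ covered by the theorem.
2. *Polylogarithmic toughness:* Since $e^{-x}\ge1-x$, we have
$$c(G)\ \ge\ \left(1-\frac{120}{t^{1/3}}-\frac{60\ln n}{\sqrt t}\right)n .$$
This is $(1-o(1))n$ whenever $t/\log^2n\to\infty$.

### 1.3 Applications

Theorem 1 makes no assumption on degrees, density or expansion. In Section 6 we apply it in two settings.

1. *Graphs without large induced stars:* If $k/d$ is large, every $k$-connected graph with no induced $K_{1,d}$ has a cycle of length $\Omega\big(n^{1-O(\sqrt{d/k})}\big)$.
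2. *Prescribed endpoints:* In a $t$-tough graph, any two vertices are joined by a path of at least half the length given by Theorem 1.

### 1.4 Overview

Our approach resembles the rerooting algorithm of Khan [Kha17]. That algorithm keeps the unvisited graph in pieces of a restricted shape and runs in $O(\log n)$ phases, each changing a size bound by a constant factor. The algorithm cannot choose where it enters a path. It therefore uses *path halving*: it walks from the entry vertex towards the farther end, and so takes at least half of the path. When it does have a choice of edges, it picks them so that no leftover piece falls back to an earlier phase or stage.

Our phases run in the opposite direction, making pieces grow. Our pieces are disjoint cycles, all of length at least $\lambda$, and a phase raises $\lambda$ by a factor $3/2$. A *merging traversal* enters a cycle, walks along it, and leaves for another cycle.

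Two difficulties arise. First, plain halving may discard half of every cycle in every phase, which is too much. Second, a traversal that meets a long cycle several times can cut it into short cycles and undo earlier phases.

Toughness overcomes both. Through a theorem of Mader, it supplies about $t/4$ disjoint connecting paths per short cycle. This surplus lets us restrict the traversal to a few *zones* on each cycle. The zones are small, so little is discarded. They are also far apart, so every new cycle is long. Once $\lambda\ge t$, a phase loses only an $O(1/\sqrt t)$ fraction of the covered vertices, and there are $O(\log n)$ phases.

Several ingredients have earlier sources. Merging disjoint paths in rounds goes back to Aggarwal and Anderson [AA88]. Exchanging edges along an alternating cycle is classical. It has been combined with a random sparse choice of positions by Thomassen [Tho98], and used to find second long cycles by Girão, Kittipassorn and Narayanan [GKN19].

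## 2 Preliminaries

A complete graph is Hamiltonian, so we assume throughout that $G$ is $t$-tough and not complete. "Disjoint" always means vertex-disjoint. For an integer $\lambda\ge3$ we use the following terms.

- *$\lambda$-system:* A family $\mathcal C$ of disjoint cycles of $G$, each having at least $\lambda$ vertices.
- $\mathrm{size}(\mathcal C)$: The total number of vertices on the cycles of $\mathcal C$.
- *Short cycle:* A cycle of a $\lambda$-system that has fewer than $3\lambda/2$ vertices.
- *Connector:* A path whose ends lie on two different cycles of $\mathcal C$, and whose inner vertices lie on no cycle of $\mathcal C$. It may be a single edge.

We use the standard fact that a DFS forest of an undirected graph has no cross edges: every edge joins a vertex to one of its ancestors [Tar72].

We also need a well-known consequence of Mader's theorem on disjoint paths [Mad78]. The bound below is a special case of the main theorem of [CGG+06], and algorithms appear in [Lov80, CCG08].

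**Lemma 1 (Mader).** *Let $S_1,\dots,S_r$ be pairwise disjoint vertex sets in a graph. Call a path* crossing *if its ends lie in two different sets. If $\nu$ is the largest number of disjoint crossing paths, then some set of at most $2\nu$ vertices meets every crossing path. A family of $\nu$ disjoint crossing paths can be found in polynomial time.*

## 3 Reduction to Merging Cycles

We first cover most of the graph by disjoint cycles of moderate length. After this, it only remains to merge them.

**Lemma 2.** *For every integer $\lambda\ge3$, a $\lambda$-system of size at least $(1-\lambda/t)n$ can be found in polynomial time.*

*Proof.* Let $I$ be a largest independent set of $G$. Since $G$ is not complete, $|I|\ge2$. Deleting $V\setminus I$ leaves $|I|$ components, so $n\ge t|I|$. Hence every independent set has at most $n/t$ vertices.

Start with the empty system, and let $F$ denote the set of uncovered vertices. Compute a DFS forest of $G[F]$. If the ends of some edge differ in depth by at least $\lambda-1$, then this edge and the tree path between its ends form a cycle with at least $\lambda$ vertices. Add this cycle to the system and repeat.

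When the process stops, the ends of every edge of $G[F]$ differ in depth by at most $\lambda-2$. They differ by at least 1, because there are no cross edges. Thus colouring each vertex by its depth modulo $\lambda$ splits $F$ into $\lambda$ independent sets. It follows that $|F|\le\lambda n/t$. ∎

## 4 Merging the Cycles

We now describe one *phase*. It receives a nonempty $\lambda$-system with $\lambda\ge10^4$, and returns either a single cycle or a $\lceil3\lambda/2\rceil$-system. Let

$$K=\min\{\lambda,t\}\ \ge\ 10^4 .$$

The phase maintains two invariants.

- **I1:** The current family $\mathcal C$ is a $\lambda$-system.
- **I2:** $\mathrm{size}(\mathcal C)\le W$, where $W$ is the largest size seen so far in this phase.

The size can increase during a phase, because connectors may bring in uncovered vertices.

### Algorithm

The phase is a sequence of *stages*. Let $N$ be the number of short cycles at the start of a stage. By the invariants, $N\lambda\le W$. The stage performs the first of the following steps that applies.

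1. If $\mathcal C$ consists of one cycle, return it.
2. If $N<64W/(K\lambda)$, delete the short cycles and return the others.
3. Otherwise, set
$$s=\left\lfloor \frac12\sqrt{\frac{KN\lambda}{W}}\right\rfloor . \tag{1}$$
Find connectors (Section 4.1), select zones with parameter $s$ (Section 4.2), and perform one merging traversal (Section 4.3).

In Step 3 we have $64\le KN\lambda/W\le K$, and therefore $4\le s\le\lambda$. Pseudo code is given in Appendix A.

### 4.1 Finding Connectors

Apart from Lemma 2, this is the only place where toughness is used.

**Lemma 3.** *Suppose that $\mathcal C$ has at least two cycles, of which $N\ge1$ are short. Then there are at least $KN/4$ disjoint connectors, each having at least one end on a short cycle.*

*Proof.* Take the short cycles, together with one further cycle if $N=1$. This gives $r=\max\{N,2\}$ cycles. Choose a set $S_i$ of exactly $K$ vertices on the $i$-th of them, which is possible as $K\le\lambda$.

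Let $X$ be any vertex set meeting all crossing paths. We claim that $|X|\ge Kr/2$. Suppose that exactly $y$ of the sets $S_i$ are contained in $X$, so that $|X|\ge Ky$.

- If $y\ge r-1$, then $y\ge r/2$, and the claim follows.
- Otherwise, pick a vertex outside $X$ from each of the other $r-y\ge2$ sets. These vertices lie in pairwise different components of $G-X$, since no crossing path avoids $X$. Toughness gives $|X|\ge t(r-y)\ge K(r-y)$. Adding the two bounds gives $2|X|\ge Kr$.

By Lemma 1, there are at least $Kr/4\ge KN/4$ disjoint crossing paths. Each has an end on some short cycle $C$, and its other end on a different cycle. Follow the path from $C$ until it first meets a cycle of $\mathcal C$ other than $C$. The portion from its last preceding vertex on $C$ up to that point is a connector. These connectors are subpaths of disjoint paths, so they are disjoint. ∎

### 4.2 Selecting Zones

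Orient every cycle of $\mathcal C$, and cut it into consecutive *blocks*, each having between $\lambda$ and $2\lambda-1$ vertices. To do so, give $\lambda$ vertices to each block and add the remainder to the last one. A short cycle forms a single block, and there are at most $W/\lambda$ blocks in all.

Number the vertices of a block $1,\dots,b$ along the orientation. For $1\le i\le s$, the *$i$-th zone* of the block consists of the vertices whose numbers lie in the interval $\big((i-1)b/s,\ ib/s\big]$. Since $s\le\lambda\le b$, the zones partition the block into $s$ nonempty subpaths.

A *selection* chooses one index $i_C\in\{1,\dots,s\}$ for each cycle $C$, and selects the $i_C$-th zone of every block of $C$. The stretch of $C$ between one selected zone and the next is called a *gap*. If $C$ is a single block, its only gap is the complement of its selected zone.

**Lemma 4.** *Every selection has the following properties.*

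1. *Fewer than $2\lambda/s$ vertices of a zone lie strictly between any two of its vertices.*
2. *Every gap has more than $3\lambda/4-1$ vertices.*

*Proof.* A zone in a block of $b$ vertices has fewer than $b/s+1$ vertices, and $b<2\lambda$. This gives the first property.

For the second, let $i=i_C$. Suppose that the gap starts in a block of $b$ vertices and runs up to the selected zone of the next block, which has $b'$ vertices. The two blocks may coincide. The number of vertices in the gap is

$$b-\left\lfloor\frac{ib}{s}\right\rfloor+\left\lfloor\frac{(i-1)b'}{s}\right\rfloor
\ >\ \frac{s-i}{s}\,b+\frac{i-1}{s}\,b'-1
\ \ge\ \frac{s-1}{s}\,\lambda-1 .$$

As $s\ge4$, the last expression is at least $3\lambda/4-1$. ∎

Given a selection, we define an auxiliary multigraph $\mathcal A$. Its nodes are the selected zones. Its edges are those connectors of Lemma 3 that have both ends in selected zones. It has no loops, because a connector joins different cycles. We count two parallel edges as a cycle of length two.

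**Lemma 5.** *For some selection, $\mathcal A$ contains a cycle.*

*Proof.* Choose the indices $i_C$ independently and uniformly at random. Each vertex on a cycle of $\mathcal C$ lies in a selected zone with probability $1/s$. The ends of a connector lie on different cycles, so the connector becomes an edge of $\mathcal A$ with probability exactly $1/s^2$.

By Lemma 3 and (1), the expected number of edges is at least

$$\frac{KN}{4s^2}\ \ge\ \frac W\lambda .$$

The number of nodes equals the number of blocks, which is positive and at most $W/\lambda$. So some selection gives at least as many edges as nodes, and then $\mathcal A$ is not a forest. ∎

### 4.3 Merging Traversal

Fix such a selection, and let $Z$ be a cycle of $\mathcal A$. Each zone on $Z$ is incident with exactly two edges of $Z$. The ends of these two connectors in the zone are called its *ports*. They are distinct vertices, because the connectors are disjoint.

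The traversal modifies the union of the cycles of $\mathcal C$ as follows.

1. In each zone on $Z$, delete the edges and inner vertices of the subpath of the zone that joins its two ports.
2. Add all the connectors that are edges of $Z$.

A cycle entered only once is thus traversed from one port to the other, going around the selected zone's deleted subpath. A cycle entered several times is cut into several paths.

**Lemma 6.** *The traversal produces a $\lambda$-system $\mathcal C'$. For some $j\ge1$, this system has exactly $N-j$ short cycles, and*

$$\mathrm{size}(\mathcal C')\ \ge\ \mathrm{size}(\mathcal C)-\frac{4j\lambda}{s}.$$

*Proof.* Each port loses one edge of its cycle and gains one edge of a connector. The inner vertices of the added connectors were uncovered, and now have degree two. The degrees of all other retained vertices are unchanged. Hence the resulting subgraph is a disjoint union of cycles, which we call $\mathcal C'$.

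Call a cycle of $\mathcal C$ *touched* if it contains a zone of $Z$. The untouched cycles belong to $\mathcal C'$. The first step of the traversal breaks each touched cycle into paths, which we call *segments*.

On any one cycle, the deleted subpaths lie in different selected zones. Therefore every segment contains an entire gap, in addition to the two ports at its ends. By Lemma 4(2), every segment has more than $3\lambda/4$ vertices.

Each new cycle of $\mathcal C'$ alternates between segments and connectors. A connector joins two different cycles of $\mathcal C$, so it cannot join the two ends of one segment. Thus each new cycle contains at least two segments, and has more than $3\lambda/2$ vertices. It follows that $\mathcal C'$ is a $\lambda$-system whose short cycles are exactly the untouched short cycles of $\mathcal C$.

Let $j$ be the number of touched short cycles. Every edge of $Z$ has an end on a short cycle, so $j\ge1$. A short cycle has only one selected zone, and that zone is incident with at most two edges of $Z$. Hence $Z$ has at most $2j$ edges, and so at most $2j$ zones. By Lemma 4(1), fewer than $2\lambda/s$ vertices are deleted in each of these zones. This proves the bound on the size. ∎

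**Remark.** The traversal may split a long cycle, and it need not reduce the number of cycles. It is enough that no short cycle is created. The gaps between selected zones guarantee this, however many times the traversal returns to the same cycle.

### Correctness

Lemma 6 shows that every stage preserves I1, and I2 holds by the definition of $W$. Each execution of Step 3 reduces the number of short cycles, so the phase ends after at most $n$ stages. If it ends in Step 2, every remaining cycle has at least $\lceil3\lambda/2\rceil$ vertices.

### Analysis

The zones grow as $N$ decreases, so the later stages lose more vertices per short cycle removed. The total loss is nevertheless small.

**Theorem 2.** *Given a $\lambda$-system of size $W_0>0$ with $\lambda\ge10^4$, a phase returns either a single cycle or a $\lceil3\lambda/2\rceil$-system. In both cases the output covers at least $(1-21/\sqrt K)\,W_0$ vertices, where $K=\min\{\lambda,t\}$.*

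*Proof.* Let $W\ge W_0$ be the final value of the parameter in I2. Consider the first moment at which the system has size $W$. Every later stage uses this value of $W$, so it suffices to bound the loss from that moment on.

Consider a traversal that reduces the number of short cycles from $N$ to $N-j$. Since $\lfloor x\rfloor\ge4x/5$ for $x\ge4$, equation (1) gives $s\ge\frac25\sqrt{KN\lambda/W}$. By Lemma 6, the size decreases by at most

$$\frac{4j\lambda}{s}\ \le\ 10\sqrt{\frac{\lambda W}{K}}\cdot\frac{j}{\sqrt N}\ \le\ 10\sqrt{\frac{\lambda W}{K}}\ \sum_{i=N-j+1}^{N}\frac1{\sqrt i}.$$

The ranges of $i$ for different stages are disjoint, and all lie in $[1,W/\lambda]$. Since $\sum_{1\le i\le x}i^{-1/2}\le2\sqrt x$, the traversals together lose at most

$$10\sqrt{\frac{\lambda W}{K}}\cdot2\sqrt{\frac W\lambda}\ =\ \frac{20W}{\sqrt K}$$

vertices.

If the phase ends in Step 2, it deletes fewer than $64W/(K\lambda)$ cycles, each with fewer than $3\lambda/2$ vertices. This loses at most $96W/K$ further vertices, which is at most $W/\sqrt K$ because $K\ge10^4$.

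Thus the output covers at least $(1-21/\sqrt K)\,W\ge(1-21/\sqrt K)\,W_0$ vertices. ∎

## 5 Implementation and the Main Result

### 5.1 Implementation of a stage

The connectors of Lemma 3 are computed with the algorithm of Lemma 1.

The selection of Lemma 5 is found by the method of conditional expectations. Fix the indices $i_C$ one at a time. Given the indices fixed so far, each connector becomes an edge of $\mathcal A$ with probability $0$, $1/s^2$, $1/s$ or $1$. So the conditional expectation of the number of edges is easy to compute. Choose each index to maximize it. The final selection then has at least $W/\lambda$ edges.

A DFS of $\mathcal A$ finds the cycle $Z$. Hence a stage, and therefore a phase, runs in deterministic polynomial time. The algorithm never needs to test toughness.

### 5.2 Analysis

We can now prove our main result.

**Theorem 1.** *Let $t\ge2\cdot10^6$ be an integer. Every $t$-tough graph on $n\ge3$ vertices has a cycle of length at least $(1-120\,t^{-1/3})\,n^{1-60/\sqrt t}$. Given the graph and $t$, such a cycle can be found in deterministic polynomial time.*

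*Proof.* Set $\lambda_0=\lceil t^{2/3}\rceil\ge10^4$ and $\lambda_{i+1}=\lceil3\lambda_i/2\rceil$. Lemma 2 gives a $\lambda_0$-system of size at least $(1-2t^{-1/3})\,n$. Run phases with the parameters $\lambda_0,\lambda_1,\dots$ until one of them returns a single cycle.

By Theorem 2, the system never becomes empty. So if phase $i$ is executed, then $(3/2)^{i+1}\le\lambda_i\le n$. Hence there are at most $\log_{3/2}n<2.5\ln n$ phases. The process therefore ends with a single cycle and takes polynomial time. We bound the losses in two groups.

*Phases with $\lambda_i<t$.* Here $K=\lambda_i\ge(3/2)^i\,t^{2/3}$. The fractions lost in these phases add up to at most

$$21\,t^{-1/3}\sum_{i\ge0}\left(\frac23\right)^{i/2}\ <\ 115\,t^{-1/3}.$$

Together with the initial loss, this leaves at least $(1-117\,t^{-1/3})\,n$ covered vertices.

*Phases with $\lambda_i\ge t$.* Here $K=t$. We have $21/\sqrt t<0.02$, and $1-x\ge e^{-x/(1-x)}$ for $0\le x<1$. So each such phase keeps a fraction at least $e^{-22/\sqrt t}$ of the size. Together, these phases keep a fraction at least

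$$e^{-55\ln n/\sqrt t}\ =\ n^{-55/\sqrt t}.$$

The final cycle thus has at least $(1-117\,t^{-1/3})\,n^{1-55/\sqrt t}$ vertices, which implies the stated bound. ∎

## 6 Applications

For an integer $t\ge2\cdot10^6$, let $f(n,t)=(1-120\,t^{-1/3})\,n^{1-60/\sqrt t}$.

### 6.1 Graphs without large induced stars

A graph is *$K_{1,d}$-free* if no vertex has $d$ pairwise nonadjacent neighbours. Jackson and Wormald [JW95] proved that 3-connected $K_{1,d}$-free graphs have cycles of polynomial length, with an exponent that tends to zero as $d$ grows. Higher connectivity brings the exponent close to 1.

Let $G$ be $k$-connected and $K_{1,d}$-free, and suppose that $G-X$ is disconnected. Each component of $G-X$ has at least $k$ neighbours in $X$. Each vertex of $X$ has neighbours in at most $d-1$ components. Thus $k\cdot\omega(G-X)\le(d-1)|X|$, so $G$ is $k/(d-1)$-tough. This yields the following theorem.

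**Theorem 3.** *Let $d\ge2$ and $t=\lfloor k/(d-1)\rfloor\ge2\cdot10^6$. Every $k$-connected $K_{1,d}$-free graph on $n$ vertices has a cycle of length at least $f(n,t)$, and one can be found in polynomial time.*

### 6.2 Prescribed endpoints

Let $G$ be $t$-tough, let $C$ be the cycle of Theorem 1, and let $a,b$ be distinct vertices. Since $G$ is 2-connected, Menger's theorem gives two disjoint paths from $\{a,b\}$ to $C$, each meeting $C$ only in its last vertex. Joining them by the longer arc of $C$ is one step of path halving, and gives the following theorem.

**Theorem 4.** *Let $t\ge2\cdot10^6$ be an integer. In a $t$-tough graph on $n\ge3$ vertices, any two vertices are joined by a path of length at least $f(n,t)/2$, and one can be found in polynomial time.*

## 7 Conclusion

We have shown that the shortness exponent of $t$-tough graphs tends to 1, and that toughness slightly above $\log^2n$ forces a cycle through almost all vertices.

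For constant $t$, our bound is still sublinear. Each of the $\Theta(\log n)$ phases may discard a constant fraction of the covered vertices, and nothing guarantees that they are recovered. Reabsorbing these vertices seems to be the main obstacle to a cycle of linear length, which would be the next step towards Chvátal's conjecture. It also remains to determine the smallest toughness for which $\sigma(t)>0$.

## References

- **[AA88]** A. Aggarwal and R. J. Anderson. A random NC algorithm for depth first search. *Combinatorica* 8, 1988.
- **[BBS06]** D. Bauer, H. J. Broersma and E. Schmeichel. Toughness in graphs – a survey. *Graphs and Combinatorics* 22, 2006.
- **[BBV00]** D. Bauer, H. J. Broersma and H. J. Veldman. Not every 2-tough graph is Hamiltonian. *Discrete Applied Mathematics* 99, 2000.
- **[BCPS26]** M. Bucić, M. Christoph, A. Pokrovskiy and R. Steiner. Towards the Lovász conjecture via sublinear expanders. arXiv:2606.09742, 2026.
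- **[BHJV93]** H. J. Broersma, J. van den Heuvel, H. A. Jung and H. J. Veldman. Long paths and cycles in tough graphs. *Graphs and Combinatorics* 9, 1993.
- **[CCG08]** M. Chudnovsky, W. H. Cunningham and J. Geelen. An algorithm for packing non-zero $A$-paths in group-labelled graphs. *Combinatorica* 28, 2008.
- **[CE72]** V. Chvátal and P. Erdős. A note on Hamiltonian circuits. *Discrete Mathematics* 2, 1972.
- **[CGG+06]** M. Chudnovsky, J. Geelen, B. Gerards, L. Goddyn, M. Lohman and P. Seymour. Packing non-zero $A$-paths in group-labelled graphs. *Combinatorica* 26, 2006.
- **[Chv73]** V. Chvátal. Tough graphs and Hamiltonian circuits. *Discrete Mathematics* 5, 1973.
- **[EJKS85]** H. Enomoto, B. Jackson, P. Katerinis and A. Saito. Toughness and the existence of $k$-factors. *Journal of Graph Theory* 9, 1985.
- **[EZ00]** M. N. Ellingham and X. Zha. Toughness, trees, and walks. *Journal of Graph Theory* 33, 2000.
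- **[GKN19]** A. Girão, T. Kittipassorn and B. Narayanan. Long cycles in Hamiltonian graphs. *Israel Journal of Mathematics* 229, 2019.
- **[JW95]** B. Jackson and N. C. Wormald. Long cycles and 3-connected spanning subgraphs of bounded degree in 3-connected $K_{1,d}$-free graphs. *J. Combin. Theory B* 63, 1995.
- **[Kha17]** S. Khan. Near optimal parallel algorithms for dynamic DFS in undirected graphs. SPAA 2017; arXiv:1705.03637.
- **[KK17]** A. Kabela and T. Kaiser. 10-tough chordal graphs are Hamiltonian. *J. Combin. Theory B* 122, 2017.
- **[Lov80]** L. Lovász. Matroid matching and some applications. *J. Combin. Theory B* 28, 1980.
- **[Mad78]** W. Mader. Über die Maximalzahl kreuzungsfreier $H$-Wege. *Archiv der Mathematik* 31, 1978.
- **[Tar72]** R. E. Tarjan. Depth-first search and linear graph algorithms. *SIAM Journal on Computing* 1, 1972.
- **[Tho98]** C. Thomassen. Independent dominating sets and a second Hamiltonian cycle in regular graphs. *J. Combin. Theory B* 72, 1998.
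- **[Win89]** S. Win. On a connection between the existence of $k$-trees and the toughness of a graph. *Graphs and Combinatorics* 5, 1989.

## Appendix A: Pseudo Code

```
Procedure Long-Cycle(G, t)
    if G is complete: return a Hamiltonian cycle
    λ ← ⌈t^(2/3)⌉
    𝒞 ← the λ-system of Lemma 2
    repeat
        𝒞 ← Phase(𝒞, λ)
        λ ← ⌈3λ/2⌉
    until 𝒞 is a single cycle
    return that cycle

Procedure Phase(𝒞, λ)
    K ← min(λ, t);  W ← size(𝒞)
    loop
        if 𝒞 is a single cycle: return 𝒞
        N ← number of cycles of 𝒞 with fewer than 3λ/2 vertices
        if N < 64W/(Kλ): return 𝒞 without these cycles
        s ← ⌊ ½ · sqrt(KNλ/W) ⌋
        find at least KN/4 disjoint connectors            (Lemma 3)
        select zones so that 𝒜 contains a cycle Z         (Lemma 5)
        𝒞 ← result of the merging traversal along Z       (Lemma 6)
        W ← max(W, size(𝒞))
```
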